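# Positive Ricci curvature on quotients of cohomogeneity three manifolds

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

A closed manifold of positive Ricci curvature has finite fundamental group, and in the presence of enough symmetry this is the only obstruction. This was shown for homogeneous spaces in [Na] and for cohomogeneity one manifolds in [GZ]. Schwachhöfer and Tuschmann [ST] extended both results to quotients $M/L$ by freely acting subgroups. Later, Schwachhöfer [Sch] proved that on a biquotient with finite fundamental group every normal metric has positive Ricci curvature.

In higher cohomogeneity, Searle and Wilhelm [SW] construct invariant metrics of positive Ricci curvature if the orbit space has $Ric\geq1$ and the principal orbits have finite fundamental group. Torus actions of cohomogeneity two are treated in [BM], [CG], [Re] and [T2]. Examples of cohomogeneity three with isolated singular orbits are given in [BSW] and [Wr].

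Here we give a necessary and sufficient condition for all non-abelian actions of cohomogeneity three, and extend it to their quotients. Let first $G$ be connected and $M$ simply connected. Then $M/G$ is a three-sphere with finitely many open balls removed (Proposition 2.2). Collapsing each boundary sphere to a point, we obtain $S^3$, in which the non-principal orbits form a finite graph. Closed curves without vertices count as edges. An edge receives the label $p\geq2$ if the cone angle along it is $2\pi/p$. We apply the following operations as long as possible:

* delete an isolated vertex, or an edge which ends in a vertex of valence one;
* erase a vertex of valence two, and give the resulting edge the smaller of the two labels.

The result is the *reduced graph* of the action. We call it *spherical* if it is the labelled singular set of an orbifold $S^3/\Lambda$ with $\Lambda\subset SO(4)$ finite (cf. [Du]). The empty graph is spherical.

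**Theorem A** *Let a compact connected non-abelian Lie group $G$ act effectively and with cohomogeneity three on a closed simply connected manifold $M$. Then $M$ admits a $G$-invariant metric of positive Ricci curvature if and only if the reduced graph is spherical.*

Now let $G$ be any compact Lie group acting on a closed connected manifold $M$ with principal isotropy algebra $\mathfrak h$, and let the closed subgroup $L\subset G$ act freely. The condition that $G$ be non-abelian becomes

$$[\mathfrak g,\mathfrak g]\not\subset\mathfrak l+\mathfrak h,\tag{$*$}$$

which says that the biquotients $L\backslash G/H$ are not flat. We call a metric on $M/L$ *compatible* if it makes $M/L_0\to M/G_0$ a submetry for the orbital distance of some $G_0$-invariant metric on $M$. For $L=1$, invariant metrics are compatible. If $\pi_1(M/L)$ is finite, the reduced graph is formed for the lifted action of $G_0$ on the pull back to $M$ of the universal cover of $M/L_0$.

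**Theorem B** *Let $(M,G)$ have cohomogeneity three, and let $L\subset G$ act freely and satisfy $(*)$. Then $M/L$ admits a compatible $Norm_G(L)/L$-invariant metric of positive Ricci curvature if and only if $\pi_1(M/L)$ is finite and the reduced graph is spherical.*

The necessity holds without $(*)$. We do not decide whether the sufficiency does. Under $(*)$, the quotient theorems of [ST] extend as follows.

**Theorem C** *Let $L\subset G$ act freely on $M$ and satisfy $(*)$.*

1. *Suppose that $(M,G)$ has cohomogeneity two, or cohomogeneity three and no exceptional orbits. Then $M/L$ admits a $Norm_G(L)/L$-invariant metric of positive Ricci curvature if and only if $\pi_1(M/L)$ is finite.*
2. *If $(M,G)$ has cohomogeneity three and admits an invariant metric of positive Ricci curvature, then $M/L$ admits a $Norm_G(L)/L$-invariant one.*

Both the knotting of the graph and its labels matter.

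**Theorem D** *For every knot $k$ and coprime integers $2\leq a<b$ there is a cohomogeneity three action of $SU(2)$ on an $S^4$-bundle over $S^2$ whose reduced graph is $k$ with label $a$. For the trefoil, an invariant metric of positive Ricci curvature exists if and only if $a\leq5$. For the figure eight knot, it exists if and only if $a=2$.*

The orbit spaces in these theorems need not carry quotient metrics of positive Ricci curvature. We construct instead a metric and a function $u$ with $Ric-\nabla^2u-du^2>0$, where $u$ satisfies no boundary condition. We then shrink the orbits at a rate determined by $u$. The lift of $u$ to $M$ is not smooth, and the main estimate shows that the curvature created by the shrinking pays for smoothing it, in every quotient.

Several ingredients are borrowed. Branched covers of orbit spaces were used as obstructions in [GW]. The deformation along the orbits is Cheeger's [Ch], and conformal changes near the singular orbits come from [SW]. The necks in section 5 follow ideas from [SY], [Pe], [CN] and [HNW]. Lemma 4.1(b) is a form of Perelman's gluing lemma ([Pe]; see [RT] for weights), and Lemma 6.3 adapts [BB] and [GPT].

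Section 2 describes the orbit spaces, and section 3 establishes the obstruction. In sections 4 and 5 we construct the weighted metrics, and in section 6 we lift them. Section 7 completes the proofs and gives the examples.

## 2 Orbit spaces

Throughout, the cohomogeneity $n$ is two or three, and $\pi_1(M/L)$ is finite. Principal and exceptional orbits are called *regular*. The letters $c,C$ denote positive constants.

We replace $L$ by $L_0$, $G$ by $G_0\cdot Norm_G(L_0)$, and $M$ by the pull back of the universal cover of $M/L_0$. Every element of $G$ lifts, and we replace $G$ by the compact group of all lifts. Thus we may assume that

$$L\text{ is connected and }N:=M/L\text{ is simply connected.}$$

We let $B:=M/G_0$ and $\Gamma:=G/G_0$. All data on $B$, including systems of charts and partitions of unity, are chosen $\Gamma$-invariantly.

Let $K\subset G_0$ be an isotropy group with slice $V$. The corresponding point of $B$ is *polar* if the slice representation is polar, and *special* otherwise. We recall the structure at a polar point ([Da], [PT]).

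Let $\Sigma\subset V$ be a section. Its singular vectors form finitely many *walls* $\{\ell_a=0\}$, where $\ell_a=\langle n_a,\cdot\rangle$ and $|n_a|=1$. The reflections in the walls generate a group $W_0$ with $V/K_0=\Sigma/W_0$, and $V/K=\Sigma/W$ for a finite group $W\supset W_0$. Let $\mathfrak k_a$ be the annihilator of the wall $a$, and let $V_a:=\mathfrak k_an_a$. Then $\exp\mathfrak k_a$ is transitive on the unit sphere of $\mathbb Rn_a\oplus V_a$, and

$$V=\Sigma\oplus\bigoplus_aV_a\ \text{(orthogonally)},\qquad\mathfrak k=\mathfrak h+\sum_a\mathfrak k_a,\qquad\xi x=\ell_a(x)\,\xi n_a\quad(\xi\in\mathfrak k_a,\ x\in\Sigma).\tag1$$

Smooth $W$-invariant functions $f$ on $\Sigma$ extend to smooth invariant functions on $V$. Since the gradient is equivariant, (1) gives, at regular points of $\Sigma$,

$$D^2_Vf=D^2_\Sigma f\oplus\bigoplus_b\frac{\partial_{n_b}f}{\ell_b}\,Id_{V_b}.\tag2$$

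Here $\partial_{n_b}f/\ell_b$ is the mean of $\partial_{n_b}^2f$ over the perpendicular to the wall $b$.

The sets $\Sigma/W$ are orbifold charts of $B$ ([LT]), and *smooth* refers to these charts. Every smooth $W$-invariant metric on $\Sigma$ is induced by a smooth invariant metric on $V$ ([Me], Theorem 1.2). The closed chambers, divided by $W/W_0$, also make the polar part of $B$ an orbifold with corners, whose boundary $\partial B$ consists of singular orbits. A tensor is *piecewise smooth* if in each chart it is continuous, and smooth on each closed chamber.

Representations of cohomogeneity at most two are polar. Hence special points occur only for $n=3$, and they are isolated. Their links $S(V)/K$ are two-orbifolds of curvature $\geq1$, not identically $1$. By the classification in [St] (see also [GL]), either $K_0$ has no singular orbits on $S(V)$, or the link has constant curvature $4$. In the second case the point lies on the boundary, and rescaling the link provides a chart $\mathbb R^3/W$ there as well. Of course, quotient metrics are not smooth in this chart.

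**Lemma 2.1** *Let $g$ be an invariant metric on $M$ and $\eta>0$. There is a smooth invariant function $h$ with $\|h\|_{C^1}\leq\eta$ and $\nabla^2h\leq\eta g$ which has the following property. At each regular point sufficiently close to the singular orbits, some unit vector $e$ normal to the orbit satisfies $\nabla^2h(e,e)\leq-1/\eta$.*

**Proof.** The function $\chi(t)=-\delta\sqrt{t^2+\delta^4}$ is even and concave, with $|\chi'|\leq\delta$ and $\chi''(0)=-1/\delta$. Let $r$ be the distance to the special orbits and $\beta$ a cut-off function. For small $\delta$, the function $\beta(r)\chi(r)$ satisfies the bounds, and has the last property on a neighborhood of these orbits.

Cover the rest of the singular set by charts away from the special points, with a partition of unity $\beta_j$. Using a smaller $\delta$, add

$$\sum_j\beta_j\sum_a\chi(\ell_a).\tag3$$

Each inner sum is concave on $\Sigma$, hence on $V$ by (2). All other terms of the Hessian are $O(\delta)$. On a wall, the second derivative in the direction $n_a$ is at most $-c/\delta$. ∎

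**Proposition 2.2** *If $n=2$, then $B$ is either an orbifold with positive Euler characteristic and without singular orbits, or a disc without exceptional orbits. If $n=3$, then $B$ is a three-sphere with finitely many open balls removed. The link of a boundary point is a disc with at most one interior cone point.*

**Proof.** Let $M'$ be the union of the regular orbits. The group $\pi_1(M)$ is generated by loops in an $L$-orbit. The meridians of the singular strata of codimension two lie in principal orbits. So $\pi_1(M')$ is normally generated by loops in principal orbits. These loops are killed by the surjection $\pi_1(M')\to\pi_1^{orb}(M'/G_0)$, whence $M'/G_0$ has trivial orbifold fundamental group.

For $n=2$, it is therefore a plane or a sphere with at most two cone points. This proves the first claim.

For $n=3$, apply the first claim to the unit spheres of the slices. Each $S(V)/K_0$ is a sphere, or a disc without interior cone points. The group $K/K_0$ preserves its orientation because $M'/G_0$ is orientable. Thus $B$ is a compact simply connected three-manifold with the asserted links, and we conclude by Perelman's theorem. ∎

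## 3 The obstruction

Let $n=3$, and let $B^\circ$ be the principal part of $B$, i.e. the complement of the unreduced graph. For integers $m=(m_e)$ with $1\leq m_e\leq p_e$, where $p_e$ is the label of the edge $e$, put

$$\Pi_m:=\pi_1(B^\circ)/\langle\!\langle\mu_e^{m_e}\rangle\!\rangle,$$

where $\mu_e$ is a meridian of $e$. We do not require that $m_e$ divide $p_e$.

**Proposition 3.1** *If $N$ has a compatible metric of positive Ricci curvature, then all groups $\Pi_m$ are finite.*

**Proof.** Let $\hat B$ be the completion of the cover of $B^\circ$ with deck group $\Pi_m$. Near a point with link $Y$, it is a cone over a branched cover $\hat Y$ of $Y$. This cover is finite, since lowering labels preserves the positivity of the Euler characteristic. So $\hat B$ is a proper length space on which $\Pi_m$ acts properly. The cone angles of $\hat Y$ are at most $2\pi m_e/p_e\leq2\pi$, and its boundary is convex. Hence $\hat Y$ has curvature $\geq1$ in the sense of Alexandrov.

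Call a point of $\hat B$ smooth if it lies over a regular orbit and $\hat B\to B$ is an orbifold chart there. We claim that a shortest path between principal points contains only smooth points. At a first non-smooth point, the incoming direction would be a smooth interior point of $\hat Y$, at distance $\pi$ from the outgoing one. By the maximal diameter theorem, $\hat Y$ would be the suspension of a circle of length $2\pi$, i.e. the unit sphere. Then the slice representation is polar without walls, and the point is smooth after all.

The path therefore lifts to a horizontal geodesic of $N$. This geodesic has no interior conjugate points, since a shorter curve nearby would yield a shorter curve in $\hat B$. By Myers' estimate $\hat B$ is bounded, and so $\Pi_m$ is finite. ∎

**Proposition 3.2** *If all groups $\Pi_m$ are finite, then the reduced graph is spherical.*

**Proof.** Remove from $S^3$ small balls about the vertices of the reduced graph. With its labels, the remainder is a compact orientable orbifold $O$. Its fundamental group is one of the $\Pi_m$.

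Suppose that a sphere meets the reduced graph transversally in one point, or in two points with different labels. Since all vertices have valence at least three, each side of the sphere contains a closed curve of the graph. Take $m_e=2$ on two such curves and $m_e=1$ elsewhere. Then $\Pi_m$ maps onto $\mathbb Z_2*\mathbb Z_2$, a contradiction.

Thus $O$ contains no bad two-suborbifold, and so it is covered by a manifold ([BLP]). Its universal cover is compact, hence is $S^3$ with finitely many balls removed. The deck group extends over the balls. Finally, every smooth action of a finite group on $S^3$ is conjugate to an orthogonal one ([DL]). ∎

## 4 Weighted Ricci curvature near the boundary

We call a pair $(g,u)$ of a metric and a function *positive* if

$$\mathcal R(g,u):=Ric_g-\nabla^2u-du^2>0.$$

The function $u$ is only required to be piecewise smooth, and the inequality is imposed on closed chambers. A metric which is smooth on a closed chamber is *adapted* if its normals to the walls are parallel to the $n_a$. Equivalently, its extension by reflections is continuous.

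For a piecewise smooth tensor $f$, let $f_\sigma$ be obtained by convolution with a radial kernel of width $\sigma$ in finitely many charts, patched by a partition of unity. Then $f_\sigma$ is bounded in $C^1$, and $f_\sigma\to f$ in $C^2$ away from the walls. The distributional Hessian of $f$ is bounded up to measures on the walls. Hence, in any chart,

$$D^2f_\sigma=O(1)+\sum_aJ_a\,d\ell_a^2,\qquad|J_a|\leq C/\sigma,\qquad J_a=0\ \text{ for }|\ell_a|\geq C\sigma.\tag4$$

Here $J_a$ is the integral, against a positive measure, of the jumps of $\partial_{n_a}f$ at points of the wall within distance $C\sigma$.

**Lemma 4.1**

*(a) If $(g,u)$ is positive and $g$ is adapted with convex facets, then $g$ can be made smooth by a change near $\partial B$, keeping the pair positive.*

*(b) Let two smooth positive pairs induce the same metric and function on a common compact boundary. Suppose that the sum of the second fundamental forms and the sum of the outward derivatives of the functions are nonnegative. Then the union can be smoothed near this hypersurface to a positive pair.*

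**Proof.** In (b) we use Fermi coordinates and treat the hypersurface as a wall. In both cases, let $II\geq0$ be the sum of the second fundamental forms of the two sides, and let $\omega$ be the unit conormal.

The normal derivative of the tangential part of $g$ jumps by $-2II$. The other jumps cancel in the second order part of the Ricci tensor. By (4), $Ric(g_\sigma)$ is therefore $O(1)$ plus integrals of the forms $II+(\operatorname{tr}II)\,\omega^2\geq0$. In (b) we also mollify $u$, and (4) gives $\nabla^2u_\sigma\leq C$.

Thus $\mathcal R\geq-C$ uniformly in $\sigma$. Moreover, $\mathcal R\geq c$ outside any given neighborhood of the walls once $\sigma$ is small.

Let $h$ be the function (3). Replacing $g_\sigma$ by $e^{2h}g_\sigma$ adds $-(n-2)\nabla^2h-(\Delta h)g_\sigma+O(\delta)$ to $\mathcal R$. This is at least $-C\delta$ everywhere, and at least $c/\delta$ on a neighborhood of the walls which is independent of $\sigma$. Choose first $\delta$ and then $\sigma$ small. ∎

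Let $\rho$ be a function which is positive off $\partial B$ and is locally a product of defining functions of the facets. For small $\rho_0>0$ we call $X:=\{\rho\geq\rho_0\}$ the *rounding* of $B$. The next result shows that the corners of $B$ impose no further condition.

**Proposition 4.2** *If $X$ carries a positive pair with convex boundary, then $B$ carries a positive pair whose metric is smooth near $\partial B$. Away from the boundary the two pairs are isomorphic.*

**Proof.** *Step 1: There is a positive pair on $B$ with strictly convex facets.*

A small conformal change makes $\partial X$ strictly convex. Extend the pair smoothly beyond $\partial X$. The flow of a vector field pointing outward on all facets identifies the closure of $B\setminus X$ with $\{(x,t)\mid x\in\partial X,\ 0\leq t\leq\omega(x)\}$. Here $\omega$ is locally a minimum of smooth functions, one for each facet. Replacing $\omega$ by a small multiple gives a domain diffeomorphic to $B$, whose facets are $C^2$-close to $\partial X$.

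By Lemma 4.1(a), it remains to make the metric adapted. Suppose inductively that $g$ is adapted near the boundary strata of dimension less than $d$, and let $S$ be the union of those of dimension $d$. We make $g$ adapted near $S$, preserving positivity and strict convexity.

*Step 2: A path to an adapted metric.*

Fix a smooth orbifold metric $\bar g$. Near compact parts of $S$, its normal exponential map gives coordinates $(x,s)$ with $x\in S$ and $s=(s_1,\dots,s_j)$, $s_i\geq0$, where $j=n-d$. We normalize the $s_i$ to be unit linear forms, so that they are unique up to order.

For small $|s|$, a map $(x,s)\mapsto(\exp_x(A_xs),s)$, with $A$ compactly supported, can be cut off in $s$ to a diffeomorphism. Pulling back by such a map, we may assume that the $x$- and $s$-directions are $g$-orthogonal along $S$. The product $g'$ of $g|_S$ and the normal part of $\bar g$ is adapted.

Choose compactly supported cut-off functions $\beta_1,\beta_2,\beta_3$ on $S$ such that $g$ is adapted near the points where $\beta_1<1$, and $\beta_{i+1}=1$ near the support of $\beta_i$. Write $b$ for the normal part along $S$ of the metric under consideration, and let $e=(1,\dots,1)$. Multiplication by $\exp(-2\Lambda\beta_2b(s,e))$ preserves adaptedness. Along $S$ it increases the convexity of all facets by at least $c\Lambda\beta_2$.

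Let $\Lambda$ grow from zero to a large value. Then, keeping this factor, move $g$ linearly to $(1-\beta_1)g+\beta_1g'$. We obtain a smooth path $g_t$, $0\leq t\leq1$, with normal parts $b_t$ and with these properties:

* $g_0=g$, and $g_1$ is adapted near $S$;
* all facets are strictly convex near $S$;
* $\partial_tg_t$ is supported where $\beta_3=1$, and its $xx$- and $xs$-components vanish on $S$.

Choose defining functions $\lambda_i$ of the local facets, consistently between charts. After replacing $\lambda_i$ by $\lambda_i-C\lambda_i^2$, they are strictly concave near their facets for $g$, and near $S$ for all $g_t$.

*Step 3: Interpolation.*

Let $\vartheta,\zeta:\mathbb R\to[0,1]$ be smooth, with $\vartheta=1$ on $(-\infty,2]$, $\vartheta=0$ on $[3,\infty)$, $\zeta=1$ on $[1,4]$ and $\operatorname{supp}\zeta\subset(0,5)$. For small $\eta,\tau>0$ put

$$t=\vartheta\Big(\eta\log\frac{|s|}\tau\Big),\qquad r=b_t(s,s)^{1/2},\qquad f=-\sqrt\eta\,\beta_3\,\zeta\Big(\eta\log\frac r\tau\Big)\frac{b_t(s,e)}r,$$

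$$\tilde g=g_t+f\,b_t(ds,ds).$$

Then $\tilde g=g_1$ near $S$, and $\tilde g=g$ outside $\Omega=\{x\in\operatorname{supp}\beta_3,\ |s|\leq C\tau e^{5/\eta}\}$. Let $\varrho=|s|+\tau$ and $\Theta=\varrho^{-2}|ds|^2+\varrho^{-1}g$.

At a point of $\Omega$, compare $\tilde g$ with the metric $g_t$ for the value which $t$ has at that point. Consider a derivative of the difference of order at most two, containing $i$ derivatives in $s$. It is $O(\sqrt\eta\,\varrho^{-i})$ for the $ss$-components and $O(\sqrt\eta\,\varrho^{1-i})$ for the others.

Hence the Christoffel symbols change by $O(\sqrt\eta/\varrho)$ if all three indices belong to $s$, and by $O(\sqrt\eta)$ otherwise. The curvature components with four $s$-indices are $O(\sqrt\eta/\varrho^2+1)$, and the others are $O(\sqrt\eta/\varrho+1)$. Thus on $\Omega$

$$\mathcal R(\tilde g,u)\geq-C(\sqrt\eta\,\Theta+g),\qquad\tilde\nabla^2\lambda_i\leq-cg+C\sqrt\eta\,\varrho\,\Theta.\tag5$$

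On the facet $s_i=0$, the $b_t$-gradient of $s_i$ annihilates $r$ and takes the value $1$ on $b_t(s,e)$, for fixed $t$. So $f$ adds at least $c\sqrt\eta\,\beta_3\zeta|ds|^2/\varrho$ to the second fundamental form. The variation of $t$ contributes $O(\eta)|ds|^2/\varrho$, and only where $\beta_3\zeta=1$. All other changes are $O(\sqrt\eta)$. The facets therefore remain strictly convex for small $\eta$.

*Step 4: The weight.*

Fix a small $t_0>0$. Let $e^{\kappa}$ be a smooth concave nondecreasing function which equals $(t+\tau)/2t_0$ for $t\leq t_0$ and $1$ for $t\geq3t_0$. Put $u'=\alpha\sum_\mu\kappa(\mu)$. Here $\mu$ runs over the functions $\lambda_i+\sum_{l\in I}\lambda_l$, where $I$ is a set of $j$ intersecting local facets and $i\in I$.

Choose $\delta>0$ with $\mathcal R(g,u)>\delta\,du^2$ near $\partial B$. Since $-\kappa''\geq\kappa'^2$, we can fix $\alpha>0$, independently of $\eta$ and $\tau$, so that

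$$\mathcal R(\tilde g,u+u')\geq\mathcal R(\tilde g,u)-\delta\,du^2+\alpha\sum_\mu\Big(\tfrac12\kappa'(\mu)^2d\mu^2-\kappa'(\mu)\tilde\nabla^2\mu\Big).$$

Outside $\Omega$ the sum is nonnegative, since each $\mu$ is concave.

On $\Omega$ only one set $I$ occurs. There $\kappa'(\mu)$ is comparable to $1/\varrho$, and $\sum d\mu^2\geq c|ds|^2-C|s|^2g$. By (5) the right hand side is at least $(c\alpha-C\sqrt\eta)\Theta-Cg$. This is positive if first $\eta$ and then $\tau$ are small, which completes the induction. ∎

## 5 Weighted Ricci curvature on the orbit space

We now consider three-orbifolds with mirror boundary, and we allow finitely many *conical points*. Near such a point, $g=dr^2+r^2k_r$, where $k_r$, $0\leq r<r_1$, is a smooth family of metrics on a compact two-orbifold $Y$. The link $Y$ may be bad and may have mirrors. The function $u$ is piecewise smooth on $[0,r_1)\times Y$ and constant for $r=0$. Positivity is required for $r>0$, and it implies that $k_0$ has curvature $\geq1$. Every smooth point may be regarded as conical.

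**Lemma 5.1** *Let $(g,u)$ be positive, and let $x$ be a conical point with link $Y$. Each of the following spaces carries a positive pair which agrees with $(g,u)$ away from $x$.*

*(a) The space in which a small ball about $x$ is replaced by $Z$. Here $Z$ is compact, possibly with conical points, has $Ric>0$, and $\partial Z=Y$ is strictly convex and positively curved. Away from $\partial Z$, the new metric on $Z$ is a multiple of the given one and the new function is constant.*

*(b) If $Y$ has no mirrors, the space in which a small ball about $x$ is removed and its boundary is made a mirror.*

**Proof.** For the *model cone* $g=dr^2+r^2k$, $u=\alpha\log r+const$, we have

$$\mathcal R=\alpha(1-\alpha)r^{-2}dr^2+(K_k-1-\alpha)k.$$

This is at least $cr^{-2}g$ if $0<\alpha<1$ and the curvature of $k$ satisfies $K_k>1+\alpha$.

Let $\lambda$ equal $\log r$ near $x$ and vanish further out. Passing to $(e^{-2\eta\lambda}g,u+\eta\lambda)$ changes $\mathcal R$ near $x$ by $\eta r^{-2}(g+O(\eta+r))$. So the pair stays positive for small $\eta$. It is now asymptotic to the model cone with $k=(1-\eta)^2k_0$ and $\alpha=\eta/(1-\eta)$, for which $K_k>1+\alpha$. Cutting off the error at a small radius, we may assume that it equals this cone near $x$.

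The positively curved invariant metrics on $Y$ form a path connected set. Indeed, interpolate linearly both the metrics and their curvature densities $K\,dA$, and realize the latter by conformal changes. This amounts to solving Poisson equations. The same argument shows that such metrics exist whenever $\chi(Y)>0$.

By scaling, the metrics with $K>1+\alpha$ form a path connected set as well. Let $k$ run through a path sufficiently slowly as a function of $\log r$. In this way we can arrange any such metric as the link of the model cone near $x$.

For (a), take the link $\delta^2k$, where $k$ is the metric of $\partial Z$. Cut the cone at $r=r_0$ and insert $Z$, with lengths multiplied by $\delta r_0$. On $Z$ use the function $const+\delta u_0$, where $u_0$ is supported near $\partial Z$, vanishes on $\partial Z$, and has outward derivative $1$ before scaling. For small $\delta$ this pair is positive. The principal curvatures of $\partial Z$ exceed $1/r_0$, and the outward derivative of the function is $1/r_0>\alpha/r_0$. So Lemma 4.1(b) applies.

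For (b), choose $F$ with $F(t)=t$ for $t\geq0$, $F'=0$ for $t\leq-T$, and $0\leq F''<\alpha(1-\alpha)/2$. Take the link $\delta^2k$ for a positively curved $k$. Replace the cone by $dr^2+a(r)^2k$, where $a=\delta r_0e^{F(\log(r/r_0))}$. The radial component of $\mathcal R$ is at least $(\alpha(1-\alpha)-2F'')r^{-2}>0$. The tangential components are $K_k/a^2-O(r^{-2})$, and these are positive for $r\geq r_0e^{-T-1}$ if $\delta$ is small. We cut at this radius, where the metric is a product. ∎

**Lemma 5.2** *Let $Y$ be a compact two-orbifold with $\chi(Y)>0$. Fix finitely many points of order $p$ away from its mirrors, and let $1\leq p'<p$. Let $Z$ be the closed cone over $Y$, in which the outer halves of the corresponding rays carry the label $p'$ instead of $p$. Then $Z$ has a metric as in Lemma 5.1(a), invariant under any given finite group of symmetries of these data.*

**Proof.** Choose an invariant metric $k$ on $Y$ with $K_k>1$. By a $C^2$-small change, we may assume that its curvature is constant near the given points. There $k=d\theta^2+j(\theta)^2d\varphi^2$, with $j=\sin(\lambda\theta)/\lambda p$ and $\lambda>1$.

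The metric $dr^2+\sin^2r\,k$ has $Sec\geq1$. Near one of the rays it equals $g_{S^2}+f_0^2d\varphi^2$, where $(r,\theta)$ are polar coordinates about a point $o\in S^2$ and $f_0=\sin r\,j(\theta)$. We have $\nabla^2f_0\leq-f_0g_{S^2}$ and $f_0\leq\ell/p$, where $\ell=\sin r\sin\theta$.

Rotate $S^2$ about the point $w=(\frac12,0)$ by a small angle $\sigma$, moving the outer part of the ray into $\{\ell>0\}$. Let $\ell'$ and $o'$ be the images of $\ell$ and $o$. On $\{\ell\geq0,\ \ell'\geq0\}$ replace $f_0$ by

$$f=\mu(f_0,\ell'/p').$$

Here $\mu$ is concave, nondecreasing, homogeneous of degree one and smooth off the origin, and it equals the minimum outside a thin sector about the diagonal.

Then $\nabla^2f\leq-fg_{S^2}$, so that $Sec\geq1$. Since $p'<p$, we have $f=f_0$ outside a sector of angle $O(\sigma)$ about the outer part of the ray. Near the new axis $\{\ell'=0\}$ we have $f=\ell'/p'$, which gives the cone angle $2\pi/p'$. The point $w$ is conical.

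Let $r'$ be the distance from $o'$, and let $\beta(\theta)$ be a fixed cut-off function which equals $1$ near $0$. We cut along $(1-\beta)r+\beta r'=1$. Where $\beta\neq1$, this surface is $C^2$-close to $\{r=1\}$ in the unchanged metric. Where $\beta=1$, it lies over a convex circle which meets the new axis orthogonally. There $\partial_{r'}f/f>0$, because $r$, $\theta$ and $\ell'$ increase along the rays from $o'$. So the boundary is strictly convex, and it is positively curved by the Gauss equation. ∎

**Theorem 5.3** *Suppose that $n=2$, or that $n=3$ and the reduced graph is spherical. Then $B$ carries a positive pair $(g_B,u)$ such that $g_B$ is induced by a smooth $G$-invariant metric on $M$. Near each special point, $u$ is constant and $g_B$ is induced by a metric of constant positive curvature on the slice.*

**Proof.** If $n=2$, then by Proposition 2.2 either $B$ is closed and has a positively curved metric, or its rounding has the metric of a hemisphere. We take $u=0$, and in the second case we apply Proposition 4.2.

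Let $n=3$, and regard the rounding $X$ as an orbifold with mirror boundary and conical points. We simplify $X$ by two moves, applied to $\Gamma$-orbits.

*(i) Collapse to a point a boundary sphere which has positive orbifold Euler characteristic.*

By Lemma 5.1(b), a positive pair on the new space gives one on the old space.

*(ii) If an interior point $w$ has link $S^2(p,p')$ with $1\leq p'<p$, lower to $p'$ the label of the edge $e$ of order $p$ issuing from $w$.*

Let $x$ be the other end of $e$, which may lie on the boundary. If $x\in\Gamma w$, then an element of $\Gamma$ reverses $e$, and we take for $x$ the midpoint of $e$ instead. The old space arises from the new one by replacing a ball about each point of $\Gamma x$ by a space $Z$ as in Lemma 5.2, with $Y$ the old link of that point. By Lemma 5.1(a), a positive pair on the new space again gives one on the old space.

Neither move changes the reduced graph, and each decreases the total number of edges and boundary spheres. When no move is possible, there are no vertices of valence less than three, so the graph is reduced. Since it is spherical, move (i) has removed all boundary spheres. Thus we have arrived at $S^3/\Lambda$. By [DL], this orbifold has a $\Gamma$-invariant round metric, which with $u=0$ is a positive pair. Hence $X$ carries a positive pair.

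We now apply Lemma 5.1(a) with the caps $dr^2+\sin^2r\,k$, $r\leq1$. At the interior special points we take for $k$ the metric of $S(V)/K$. At all other conical points we take $k$ of curvature one, which makes them smooth. Proposition 4.2 then gives a positive pair on $B$. A last application of Lemma 5.1(a) inserts the caps over $S(V)/K$ at the special points of the boundary.

The resulting metric $g_B$ is locally induced by smooth invariant metrics on $M$, by [Me] at polar points and by construction at special points. Inducing $g_B$ is a convex condition on the dual metric on $T^*M$. So we may patch the dual metrics and average over $G$. ∎

## 6 The Cheeger trick with variable parameters

Consider the ideals

$$\mathfrak g':=[\mathfrak g,\mathfrak g]+\mathfrak l+\mathfrak h\ \subset\ \mathfrak g_1\ \subset\ \mathfrak g_2\ \subset\ \mathfrak g.$$

Here $\mathfrak g_1$ is spanned by $\mathfrak g'$ and all the algebras $\mathfrak k_a$, and $\mathfrak g_2$ by $\mathfrak g'$ and all isotropy algebras. By (1), $\mathfrak g_1$ contains the isotropy algebras of all polar points. Condition $(*)$ means that

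$$q:=\dim\mathfrak g'-\dim\mathfrak l-\dim\mathfrak h\geq1.$$

Fix an $Ad_G$-invariant inner product $Q_0$ which is rational on the center. It gives an orthogonal decomposition $\mathfrak g=\mathfrak g'\oplus\mathfrak t_1\oplus\mathfrak t_2\oplus\mathfrak t_3$ along this chain, with central $\mathfrak t_i$. The torus $T_3=\exp\mathfrak t_3$ acts on $N$ with finite isotropy. We use $Q_0$ to identify symmetric tensors on $\mathfrak g$ with endomorphisms.

**Lemma 6.1** *Let $\mathfrak k$ be an isotropy algebra, $\mathfrak l'$ a conjugate of $\mathfrak l$, $Q$ a biinvariant inner product, and $\mathcal H=(\mathfrak l'+\mathfrak k)^\perp_Q$. For $z\in\mathcal H$, the component of $z$ in $[\mathfrak g,\mathfrak g]$ has norm at most*

$$C\max\{|[z,z']|:z'\in\mathcal H,\ |z'|\leq1\}.$$

*The constant is uniform for $Q$ in a compact set.*

**Proof.** Suppose that $[z,\mathcal H]=0$. Subtracting a central element, we may assume that $z$ lies in $[\mathfrak g,\mathfrak g]+\mathfrak l'+\mathfrak k$. The corresponding biquotient of the group with this Lie algebra has finite fundamental group ([ST], Theorem 2.1). Hence its normal metric has positive Ricci curvature ([Sch]). But both the curvature of the group and O'Neill's tensor vanish on commuting horizontal vectors, so $z=0$.

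Thus the kernel of $z\mapsto[z,\cdot]|_{\mathcal H}$ is the intersection of $\mathcal H$ with the center. Its dimension does not depend on $Q$ or on the conjugates chosen. As there are finitely many orbit types, the estimate follows by compactness. ∎

Let $v>0$ be piecewise smooth on $B$, and put $\Delta_v:=\Delta+\langle\nabla\log v,\nabla\,\cdot\,\rangle$. Near each special point, $v$ will be a smooth function of $r^2$, and the metric will be a radial conformal change of the one in Theorem 5.3. Thus $\Delta_vr=2/r+O(1)$ there.

**Lemma 6.2** *Let $x$ be a generic point of a facet, or a special point. There is a function $\psi_x$ with $\Delta_v\psi_x\geq1$ on the regular part, whose lift to $M$ is smooth outside a small neighborhood of the orbit $x$. In the first case $\psi_x$ is piecewise smooth near $x$. In the second case its lift is smooth off this orbit, and $\psi_x=ar^{-3/2}+b$ near $x$.*

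**Proof.** Remove balls of a small radius $r_1$ about $x$ and about all special points. On the remaining orbifold solve $\Delta_v\psi=1$, with $\psi=\Lambda$ on the sphere about $x$ and $\psi=0$ on the other spheres. The solution lies in all $W^{2,p}$. The first order term is then an invariant function which is Hölder continuous on closed chambers, so $\psi$ is of class $C^2$.

For large $\Lambda$, Hopf's lemma gives $\partial_r\psi>0$ on the other spheres. Extend $\psi$ into these balls by a small positive multiple of $r^2-r_1^2$.

In the ball about $x$, extend it by $\Lambda+\Lambda'\varphi$ with $\Lambda'$ large. Here $\Delta_v\varphi>0$, and $\varphi=0$ and $\partial_r\varphi<0$ on the sphere. If $x$ is special, take $\varphi=r^{-3/2}-r_1^{-3/2}$. Otherwise, extend $v$ smoothly from one half of the ball to the whole ball. Take the Dirichlet Green function with pole in the other half, and add a small multiple of the Dirichlet solution of $\Delta_v\varphi'=1$.

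All creases along the spheres are convex, so a regularized maximum removes them. Finally, approximate in $C^2$ to obtain smoothness, and multiply by a constant. ∎

**Lemma 6.3** *If the orbifold $N/T_3$ has a $Norm_G(L)$-invariant metric $\check g$ of positive Ricci curvature, then so does $N$, with $N\to N/T_3$ a Riemannian submersion.*

**Proof.** Choose an equivariant connection $\omega$ with harmonic curvature $F$, and let $\Phi=\sum_{i,j}F_{ij}\otimes F_{ij}$. The integral of $\Phi$ is positive definite. Otherwise, a component of $\omega$ would be a closed form without zeros on the closed simply connected manifold $N$. Hence we can solve $\frac14\Phi-\frac12\Delta Z=const>0$ equivariantly.

Consider $\check g+\delta^2(Q_0+\delta^2Z)(\omega,\omega)$. In orthonormal frames, its Ricci tensor has horizontal part $Ric(\check g)+O(\delta^2)$, vertical part $\delta^2(\frac14\Phi-\frac12\Delta Z)+O(\delta^4)$, and mixed part $O(\delta^3)$. So it is positive for small $\delta$. ∎

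**Theorem 6.4** *If $(*)$ holds and $B$ carries a pair $(g_B,u)$ as in Theorem 5.3, then $N$ has a compatible $Norm_G(L)/L$-invariant metric of positive Ricci curvature.*

**Proof.** By Lemma 6.3 we may replace $L$ by $LT_3$, allowing $N$ to be an orbifold. This absorbs $\mathfrak t_3$ into $\mathfrak g'$ and does not change $q$. For the inner products used below, it only removes the central summand $\mathfrak t_3$ from $\mathcal H$, so Lemma 6.1 remains valid. Let $g$ be an invariant metric on $M$ inducing $g_B$.

*Step 1: The metrics.*

For a generic point $x$ of a facet, let $\Pi_x$ be the orthogonal projection onto $\mathfrak t_1\cap(\mathfrak g'+\mathfrak k_a)$. Finitely many of these spaces span $\mathfrak t_1$. Apply Lemma 6.2 with $v=e^u$, and let $\Psi_1$ be the $\Gamma$-average of $\sum\psi_x\Pi_x$. Define

$$P:=e^{-2u/q}Id_{\mathfrak g'}\oplus(Id_{\mathfrak t_1}+\delta\Psi_1).$$

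Over the regular part of $B$, consider the auxiliary metric

$$g_B+e^{2u/q}g_{\mathbb R^q}+(Id+\delta\Psi_1)^{-1}\qquad\text{on }B\times\mathbb R^q\times\mathfrak t_1.\tag6$$

Its Ricci tensor is $\mathcal R(g_B,u)+(1-1/q)du^2+O(\delta)$ on $TB$, and $\frac\delta2\Delta_{e^u}\Psi_1+O(\delta^2)$ on $\mathfrak t_1$. There are no mixed terms. Fix $\delta>0$ so that $Ric\geq c$ on $TB\oplus\mathfrak t_1$.

Let $h$ be given by Lemma 2.1. For small $\eta$, the bound $Ric\geq c$ on $TB\oplus\mathfrak t_1$ persists when (6) is multiplied by $e^{2h}$.

Near the special orbits, $P$ is smooth on $M$. Elsewhere we mollify it at the scale $\varepsilon$, obtaining $P_\varepsilon$. By construction, the coefficients $J_a$ in (4) lie in $Sym^2(\mathfrak g'+\mathfrak k_a)$.

Let $\Psi_2:M\to Sym^2\mathfrak t_2$ be a smooth equivariant function, to be chosen in Step 5. We always assume that $\varepsilon\|\Psi_2\|_{C^2}\leq1$. Put

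$$Q:=e^{2h}P_\varepsilon^{-1}\oplus(Id_{\mathfrak t_2}+\varepsilon^2\Psi_2)^{-1}.$$

This is a family of biinvariant inner products on $\mathfrak g$, parametrized by $B$. Give $M\times G_0$ the metric $e^{2h}g+\varepsilon^2Q$. The map $(p,\gamma)\mapsto\gamma p$ induces a $G$-invariant metric on $M$, and hence a compatible invariant metric on $N$. It suffices to bound its Ricci curvature from below by a positive constant on the regular part.

*Step 2: The curvature.*

Write tangent vectors at $(p,\gamma)$ as $Y=(y,z/\varepsilon)$, with $z=z_1+z_2\in\mathfrak g_1\oplus\mathfrak t_2$. Let $\theta=e^{2h}g(y,\cdot)$ and $\mathfrak l'=Ad_{\gamma^{-1}}\mathfrak l$. Then $Y$ is horizontal over $N$ if and only if

$$\theta(\xi^*)=\varepsilon Q(z,\xi)\ \text{ for all }\xi\in\mathfrak g,\qquad Q(z,\mathfrak l')=0,\tag7$$

where $\xi^*$ is the action field. Let $Y$ be a horizontal unit vector, $Y^i$ a horizontal orthonormal basis, and $A$ O'Neill's tensor. Put

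$$\bar Y=(y,z_1),\qquad\nu=|\bar Y|+\varepsilon,\qquad\mathcal P=\sum_i\Big(\frac{|[z,z^i]|^2}{4\varepsilon^2}+3|A_YY^i|^2\Big),\qquad R=\sqrt{\nu^2+\mathcal P}.$$

For a metric $g+\varepsilon^2E$, with $E$ a biinvariant family, the curvature on $Y\wedge Y'$ is

$$R^g(y,y',y',y)+\frac{|[z,z']|^2}{4\varepsilon^2}-\tfrac12\Big(\nabla^2_{y,y}E(z',z')-2\nabla^2_{y,y'}E(z,z')+\nabla^2_{y',y'}E(z,z)\Big),\tag8$$

up to terms which are quadratic in $dE$ and contain no power of $\varepsilon$. O'Neill's formula therefore gives

$$Ric(Y)=\mathcal K+\mathcal P+\tfrac12\varepsilon^2(\mathcal L\Psi_2)(z_2,z_2)+O_{\Psi_2}(\varepsilon^2\nu).\tag9$$

Here $\mathcal K$ is the sum of the curvatures of $e^{2h}(g+\varepsilon^2P_\varepsilon^{-1})$ on the $\bar Y\wedge\bar Y^i$, without the bracket terms. Further, $\mathcal L\Psi_2=\sum_i\nabla^2\Psi_2(\bar Y^i,\bar Y^i)$, with the Hessian taken in the same metric.

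For a unit vector $\xi\in\mathfrak g$, the vertical field $(\xi^*,-\xi)$ has length at most $C(|\xi^*|+\varepsilon)$. Let $Y'$ be horizontal of bounded length, with covector $\theta'$. On $(Y,Y')$, the differential of the dual form of this field equals

$$2\theta'(\nabla_y\xi^*)\pm Q(\xi,[z,z'])+O(\varepsilon\nu).$$

It also equals $-2\langle A_YY',(\xi^*,-\xi)\rangle$. Consequently

$$|\theta'(\nabla_y\xi^*)|\leq C(|\xi^*|+\varepsilon)R.\tag{10}$$

*Step 3: We have $\mathcal K+\mathcal P\geq\frac12\mathcal P-C\nu^2+\mathcal S$, with $C$ independent of $\eta$, $\varepsilon$ and $\Psi_2$. Here $\mathcal S\geq0$ everywhere, and $\mathcal S\geq c|\bar Y|^2/\eta$ on a neighborhood $U$ of the singular orbits which depends only on $h$.*

We first treat the conformal factor. The form $S=C\eta\langle\cdot,\cdot\rangle-\nabla^2h$ is nonnegative. Up to $O(\eta\nu^2)$, the factor contributes

$$\mathcal S=\sum_i\Big(S(\bar Y,\bar Y)|\bar Y^i|^2-2S(\bar Y,\bar Y^i)\langle\bar Y,\bar Y^i\rangle+S(\bar Y^i,\bar Y^i)|\bar Y|^2\Big)\geq0.$$

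Near the singular orbits, take $e$ from Lemma 2.1. Then $S\geq\omega^2/\eta$ for $\omega=S(e,\cdot)/S(e,e)$. As $n\geq2$, there is a unit vector $e'\in\ker\omega$ normal to the orbit. Testing with the horizontal vectors $(e,0)$ and $(e',0)$ gives

$$\eta\,\mathcal S\geq c\big(|\bar Y-\omega(\bar Y)e|^2+\omega(\bar Y)^2\big)\geq c|\bar Y|^2.$$

By (8), the only other unbounded terms in $\mathcal K$ come from $\nabla^2P_\varepsilon$. They are absent near the special orbits. So consider a polar point, and let $\mathfrak m=\mathfrak k^\perp$. We use the $K$-equivariant coordinates $\mathfrak m\oplus V\ni(\xi,w)\mapsto\exp(\xi)w$, and work at a regular point $x\in\Sigma$ near $0$.

Put $r_b=|\ell_b(x)|+\varepsilon$, and let $y_b,\theta_b$ be the components along $V_b$. By (2) and (4),

$$\nabla^2P_\varepsilon(y,y)=O(|y|^2)+\sum_aJ_a\,d\ell_a(y)^2+\sum_{a,b}J_{ab}|y_b|^2.\tag{11}$$

Here $J_{ab}$ is the mean of $\langle n_a,n_b\rangle^2J_a$ over the perpendicular from $x$ to the wall $b$. Thus $J_{ab}\in Sym^2(\mathfrak g'+\mathfrak k_a)$ and $|J_{ab}|\leq C/r_b$. Moreover, $J_{ab}=0$ unless $r_a\leq Cr_b$. We need four estimates, whose constants involve only the $C^1$-norm of $h$.

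(a) Let $g^{bc}$ denote the blocks of the dual metric. At a point of $\Sigma$, the dual metric restricts to an invariant quadratic form on the conormal space of the orbit. By (2), applied to the slice representation at that point, this form is block diagonal. Hence $g^{b\Sigma}=O(r_b)$, and $g^{bc}=O(r_b+r_c)$ for $c\neq b$.

Since $\mathfrak k\subset\mathfrak g_1$, equations (1) and (7) give $|\theta_c|\leq C\varepsilon\nu/r_c$. On $\mathfrak m$, the covector $\theta$ is $O(\varepsilon\nu)$ plus the $K$-invariant covector $\varepsilon Q(z_2,\cdot)$. On the wall $b$, the latter is orthogonal to $V_b^*$. Altogether,

$$y_b=g^{bb}\theta_b+O(r_b\nu).$$

Applied to the vectors $Y^i$, this yields $|y^i_b|\leq C(\varepsilon/r_b+r_b)$.

(b) For unit vectors $\xi\in\mathfrak k_b$ we have $|\xi^*|\leq Cr_b$ and $\nabla_y\xi^*=\xi y+O(r_b\nu)$. The covector $\theta'=\langle n_b,\cdot\rangle$ annihilates the orbit, so (10) applies to it. It gives $|y_b|\leq Cr_bR$. By (a), (1) and (7), it follows that

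$$\varepsilon|Q(z,\xi)|\leq Cr_b^2R.$$

(c) Suppose that $r_b\leq C\varepsilon$, and fix $\xi\in\mathfrak k_b$ with $\xi n_b\neq0$. The covector $\theta'=\langle\xi n_b,\cdot\rangle$ is $O(\varepsilon)$ on all action fields. Since $\mathfrak l'\cap\mathfrak k=0$, we can make it vanish on those of $\mathfrak l'$ by a change of size $O(\varepsilon)$ on $\mathfrak m$. By (7), it then belongs to a horizontal vector of bounded length. Now (10) and (b) give $|d\ell_b(y)|\leq C\varepsilon R$.

(d) Project $x$ onto the intersection of the walls with $|\ell_b(x)|\leq\varepsilon$, and let $\mathfrak k'$ be the isotropy algebra of the image. All walls through the image have $r_b\leq C\varepsilon$. So by (b), $z$ lies within $C\varepsilon R$ of $\mathcal H=(\mathfrak l'+\mathfrak k')_Q^\perp$.

By (1) we have $|\xi^*(x)|\geq c\,\varepsilon\operatorname{dist}(\xi,\mathfrak k')$ for all $\xi\in\mathfrak g$. Hence, for every unit vector $z'\in\mathcal H$, equation (7) has a bounded solution $\theta'$. It follows that $|[z,z']|\leq C\varepsilon R$. By Lemma 6.1, the component of $z$ in $[\mathfrak g,\mathfrak g]$ is at most $C\varepsilon R$.

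Let $|z|_a$ be the norm of $Q(z,\cdot)$ on $\mathfrak g'+\mathfrak k_a=[\mathfrak g,\mathfrak g]+\mathfrak l'+\mathfrak k_a$. Then $|z|_a\leq C\nu$, and $|z|_a\leq Cr_a^2R/\varepsilon$ by (b) and (d).

Now insert (11) into (8). A term $J_a$ occurs only if $r_a\leq C\varepsilon$, and it contributes at most

$$C\varepsilon^{-1}\big(d\ell_a(y)^2+|z|_a^2\big)\leq C\varepsilon R^2.$$

A term $J_{ab}$ occurs only if $r_a\leq Cr_b$, and it contributes at most

$$Cr_b^{-1}\Big(|y_b|^2+(\varepsilon/r_b+r_b)^2|z|_a^2\Big)\leq Cr_bR^2.$$

For $|x|$ and $\varepsilon$ small, the total is at most $\frac12R^2$. The claim follows by compactness.

We now fix $\eta$ so small that $\mathcal K+\mathcal P\geq|\bar Y|^2-C\varepsilon^2$ on $U$.

*Step 4: We have $\mathcal K+\mathcal P\geq cR^2-C\varepsilon^2$ everywhere, with constants independent of $\varepsilon$ and $\Psi_2$.*

Consider a convergent sequence of points outside $U$, and vectors with $\varepsilon/|\bar Y|\to0$. Rescale so that $|\bar Y|=1$, and suppose that $\mathcal K+\mathcal P$ stays bounded above. Then $\mathcal P$ is bounded by Step 3.

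By (7), the horizontal spaces converge to the sum of the normal space of the orbit and $\mathcal H=(\mathfrak l'+\mathfrak h)^\perp_Q$. The limit of $y$ is normal to the orbit. The limit of $z_1$ lies in $\mathcal H$ and commutes with $\mathcal H$, so it lies in $\mathfrak t_1$ by Lemma 6.1.

The formula preceding (10) shows that, in the limit, the $A$-terms are at least those of $M\to B$. Moreover, $P_\varepsilon\to P$ in $C^2$ and $\dim(\mathcal H\cap\mathfrak g')=q$. By (8), the lower limit of $\mathcal K+\mathcal P$ is therefore at least the Ricci curvature of $e^{2h}$ times the metric (6), on a unit vector of $TB\oplus\mathfrak t_1$. This is at least $c$.

Thus, outside $U$, we have $\mathcal K+\mathcal P\geq c|\bar Y|^2$ whenever $|\bar Y|\geq C\varepsilon$. For the remaining vectors, Step 3 gives $\mathcal K+\mathcal P\geq-C\varepsilon^2$. Hence $\mathcal K+\mathcal P\geq c\nu^2-C\varepsilon^2$ everywhere. A convex combination of this inequality with the one in Step 3 proves the claim.

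*Step 5: The choice of $\Psi_2$.*

For $\varepsilon$ small in terms of $\Psi_2$, Step 4 and (9) yield

$$Ric(Y)\geq2c_0R^2+\varepsilon^2\Big(\tfrac12(\mathcal L\Psi_2)(z_2,z_2)-C_0\Big),\tag{12}$$

with $c_0,C_0$ independent of $\Psi_2$.

For a special point $x$, let $\Pi_x$ be the orthogonal projection onto the image of its isotropy algebra in $\mathfrak t_2$. These images span $\mathfrak t_2$. Let $r$ be the distance to the orbit $x$, and let $\xi$ be a unit vector in the isotropy algebra of the nearest point of this orbit. Then $\nabla_{\nabla r}\xi^*=\xi^*/r+O(r^2)$. Since $\nabla\xi^*$ is skew, (10) with $\theta'=dr$ and (7) give $\varepsilon|Q(z,\xi)|\leq C(r+\varepsilon)^2R$.

For any small $r_0>0$ and $\varepsilon\leq r_0^2$, we conclude that

$$c_0R^2\geq\varepsilon^2\Phi(z_2,z_2),$$

where $\Phi=c(r+r_0)^{-4}\Pi_x$ on a fixed neighborhood of each special orbit, and $\Phi=0$ elsewhere.

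On compact sets of regular orbits, $\mathcal L$ converges on invariant functions to $\Delta_v$ for the metric $e^{2h}g_B$. Here $v$ is the fibre volume density of $e^{2h}$ times (6). Take the corresponding functions $\psi_x$ from Lemma 6.2. Round them off on $\{r\leq r_0\}$ to smooth functions on $M$, with Hessian $O(r_0^{-7/2})$ there. Let $\Psi$ be the $\Gamma$-average of $\Lambda\sum\psi_x\Pi_x$.

Choose first $\Lambda$ large and then $r_0$ small. Since $r_0^{-4}$ dominates $\Lambda r_0^{-7/2}$, we obtain

$$\tfrac12\Delta_v\Psi+\Phi\geq C_0+3$$

on the regular part.

Finally, $\mathcal L\Psi$ is bounded uniformly in $\varepsilon$. Put $\Psi_2=\Psi-h'Id$, where $h'$ comes from Lemma 2.1 with a parameter $\eta'$. This adds at least $-C\eta'$ to $\mathcal L\Psi$ everywhere, and at least $c/\eta'$ near the singular orbits. So if first $\eta'$ and then $\varepsilon$ are small, we have $\frac12\mathcal L\Psi_2+\Phi\geq C_0+2$ on the whole regular part. By (12),

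$$Ric(Y)\geq c_0|\bar Y|^2+\varepsilon^2\big((C_0+1)|z_2|^2-C_0\big)\geq\varepsilon^2$$

for small $\varepsilon$, since $|\bar Y|^2+|z_2|^2=1$. ∎

## 7 Quotients and knotted examples

**Proof of Theorems A and B.** The conditions in Theorem B are necessary by the Bonnet-Myers theorem and Propositions 3.1 and 3.2. This part does not use $(*)$. They are sufficient by Theorems 5.3 and 6.4.

For an effective action, $\mathfrak h$ contains no nonzero ideal. So $(*)$ holds for $L=1$ whenever $G$ is connected and non-abelian, which gives Theorem A. ∎

**Proof of Theorem C.** In cohomogeneity two, apply Theorems 5.3 and 6.4. In cohomogeneity three without exceptional orbits, the reduced graph is empty. This proves the first part.

In the second part, $\pi_1(M)$ and hence $\pi_1(M/L)$ are finite. The reduced graph for $L=1$ is spherical by section 3. The cover of $M$ used for $L$ is the quotient of the universal cover by the image of $\pi_1(L_0)$. This image lies in the connected group of lifts of $G_0$, so both covers have the same orbit space. Thus Theorem B applies. ∎

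**Proof of Theorem D.** By [Fi] and [Pa], there is a smooth circle action on $S^4$ with orbit space $S^3$ and two fixed points, whose exceptional orbits form two arcs with labels $a$ and $b$ which close up to the knot $k$. The manifold $M=SU(2)\times_{S^1}S^4$ is a simply connected $S^4$-bundle over $S^2$ with the same orbit space. Its reduced graph is $k$ with label $a$.

This graph is spherical if and only if the $a$-fold cyclic branched cover of $k$ has finite fundamental group. For the trefoil, this cover is the Brieskorn manifold $\Sigma(2,3,a)$, whose fundamental group is finite exactly for $a\leq5$. For the figure eight knot, it is a lens space for $a=2$, flat for $a=3$, and hyperbolic for $a\geq4$. Now apply Theorem A. ∎

## References

[BB] L. Bérard-Bergery, *Certains fibrés à courbure de Ricci positive*, C. R. Acad. Sci. Paris 286 (1978).

[BLP] M. Boileau, B. Leeb, J. Porti, *Geometrization of 3-dimensional orbifolds*, Ann. of Math. 162 (2005).

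[BM] Ya. V. Bazaikin, I. V. Matvienko, *On four-dimensional $T^2$-manifolds of positive Ricci curvature*, Siberian Math. J. 48 (2007).

[BSW] S. Bechtluft-Sachs, D. J. Wraith, *On the curvature of G-manifolds with finitely many non-principal orbits*, arXiv:1107.4907.

[CG] D. Corro, F. Galaz-García, *Positive Ricci curvature on simply-connected manifolds with cohomogeneity-two torus actions*, arXiv:1609.06125.

[Ch] J. Cheeger, *Some examples of manifolds of nonnegative curvature*, J. Diff. Geom. 8 (1973).

[CN] T. Colding, A. Naber, *Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications*, Geom. Funct. Anal. 23 (2013).

[Da] J. Dadok, *Polar coordinates induced by actions of compact Lie groups*, Trans. AMS 288 (1985).

[DL] J. Dinkelbach, B. Leeb, *Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds*, Geom. Topol. 13 (2009).

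[Du] W. Dunbar, *Geometric orbifolds*, Rev. Mat. Univ. Complut. Madrid 1 (1988).

[Fi] R. Fintushel, *Locally smooth circle actions on homotopy 4-spheres*, Duke Math. J. 43 (1976).

[GL] C. Gorodski, A. Lytchak, *Isometric actions on spheres with an orbifold quotient*, Math. Ann. 365 (2016).

[GPT] P. Gilkey, J. Park, W. Tuschmann, *Invariant metrics of positive Ricci curvature on principal bundles*, Math. Z. 227 (1998).

[GW] K. Grove, B. Wilking, *A knot characterization and 1-connected nonnegatively curved 4-manifolds with circle symmetry*, Geom. Topol. 18 (2014).

[GZ] K. Grove, W. Ziller, *Cohomogeneity one manifolds with positive Ricci curvature*, Invent. Math. 149 (2002).

[HNW] E. Hupp, A. Naber, K.-H. Wang, *Lower Ricci curvature and nonexistence of manifold structure*, Geom. Topol. 29 (2025).

[LT] A. Lytchak, G. Thorbergsson, *Curvature explosion in quotients and applications*, J. Diff. Geom. 85 (2010).

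[Me] R. A. E. Mendes, *Extending tensors on polar manifolds*, arXiv:1308.2412.

[Na] J. Nash, *Positive Ricci curvature on fibre bundles*, J. Diff. Geom. 14 (1979).

[Pa] P. S. Pao, *Nonlinear circle actions on the 4-sphere and twisting spun knots*, Topology 17 (1978).

[Pe] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in: Comparison Geometry, MSRI Publ. 30 (1997).

[PT] R. Palais, C.-L. Terng, *Critical Point Theory and Submanifold Geometry*, Lecture Notes in Math. 1353 (1988).

[Re] P. Reiser, *Positive Ricci curvature on twisted suspensions*, arXiv:2401.06587.

[RT] P. Reiser, F. Tripaldi, *Surgery and positive Bakry-Émery Ricci curvature*, preprint (2024).

[Sch] L. J. Schwachhöfer, *On the Ricci curvature of normal metrics on biquotients*, arXiv:math/0702612.

[ST] L. J. Schwachhöfer, W. Tuschmann, *Metrics of positive Ricci curvature on quotient spaces*, arXiv:math/0303092.

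[St] E. Straume, *On the invariant theory and geometry of compact linear groups of cohomogeneity $\leq3$*, Diff. Geom. Appl. 4 (1994).

[SW] C. Searle, F. Wilhelm, *How to lift positive Ricci curvature*, Geom. Topol. 19 (2015).

[SY] J.-P. Sha, D. Yang, *Positive Ricci curvature on the connected sums of $S^n\times S^m$*, J. Diff. Geom. 33 (1991).

[T2] *Positive Ricci curvature for prescribed two-torus actions on simply connected four-manifolds*, arXiv:2612.37486.

[Wr] D. J. Wraith, *G-manifolds with positive Ricci curvature and many isolated singular orbits*, arXiv:1211.3670.
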